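\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}

\title{Coloring every graph with $\ceil{\frac23(\Delta+1)+\frac13\omega}$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed conjectured that every graph satisfies
$\chi\le\ceil{(1-\varepsilon)(\Delta+1)+\varepsilon\omega}$ with
$\varepsilon=\frac12$. The best value in the literature is $\varepsilon=0.119$,
and it requires $\Delta$ to be large. We prove the inequality with
$\varepsilon=\frac13$ for all graphs, in the stronger form where $\Delta$ and
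$\omega$ are measured at a single vertex. Up to rounding, this establishes a
second conjecture of Reed. The proof is an elementary recoloring argument, and
it finds the coloring in polynomial time.

The same argument applies to the Borodin--Kostochka conjecture, which is known
to reduce to the case $\Delta=9$. We show that every graph with $\chi=\Delta=9$
contains $K_7$, where previously only $K_5$ was guaranteed.
\end{abstract}

\section{Introduction}
\subsection{Some history of the problem}
All graphs in this paper are finite and simple. The chromatic number $\chi$ of
a graph lies between its clique number $\omega$ and $\Delta+1$, where $\Delta$
is the maximum degree. We are interested in how large a clique is forced when
$\chi$ is near the top of this range. Brooks~\cite{Brooks} proved that
$\chi=\Delta+1\ge4$ forces $K_{\Delta+1}$. The next step has been open since
1977.

\begin{conjecture}[Borodin and Kostochka \cite{BK}]\label{BKConj}
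If $\chi=\Delta\ge9$, then $\omega\ge\Delta$.
\end{conjecture}

Reed~\cite{Reed99} proved this for $\Delta\ge10^{14}$. The threshold was
recently lowered to $5.3\times10^6$ by Liu, Sun, Wang and Zeng~\cite{LSWZ}, and
then to $750$ by Chen~\cite{Chen}. For smaller $\Delta$, work of
Kostochka~\cite{Kostochka80} and Mozhan~\cite{Mozhan} led to the following.

\begin{thm}[Cranston and Rabern \cite{BigCliques}]\label{CRBig}
If $\chi=\Delta\ge13$, then $\omega\ge\Delta-3$.
\end{thm}

The whole of Conjecture~\ref{BKConj} follows from the case $\Delta=9$, and in
that case it is enough to find much less than $K_9$. Write $K_3\vee E_6$ for a
triangle together with six more vertices, each adjacent to all of the triangle.

\begin{thm}[Cranston and Rabern \cite{Mules}]\label{CREquiv}
Conjecture~\ref{BKConj} is true if and only if $K_3\vee E_6$ is a subgraph of
each graph with $\chi=\Delta=9$.
\end{thm}

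For $\chi=\Delta=9$, however, the largest clique known to be present is still
the $K_5$ found by Borodin and Kostochka~\cite{BK}; see Galindo and
McDonald~\cite{GM}.

In 1998, Reed proposed two bounds that cover all values of $\chi$ at once.

\begin{conjecture}[Reed \cite{Reed98}]\label{ReedHalf}
For all graphs, $\chi\le\ceil{\frac12(\Delta+1)+\frac12\omega}$.
\end{conjecture}

\begin{conjecture}[Reed \cite{Reed98}]\label{ReedThird}
If $\Delta\ge3$, then $\chi\le\frac23(\Delta+1)+\frac13\omega$.
\end{conjecture}

Conjecture~\ref{ReedThird} has no rounding, and in that form the weight
$\frac13$ cannot be increased: replacing each vertex of a $5$-cycle by a
triangle gives a graph with $\Delta=\chi=8$ and $\omega=6$. Reed showed that
$\chi\le\ceil{(1-\varepsilon)(\Delta+1)+\varepsilon\omega}$ for some
$\varepsilon>0$. For large $\Delta$, Bonamy, Perrett and Postle~\cite{BPP}
obtained $\varepsilon=\frac1{26}$, and Delcourt and Postle~\cite{DP} obtained
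$\varepsilon=\frac1{13}$. The best bound of this kind that we know of is the
following.

\begin{thm}[Hurley, de Joannis de Verclos and Kang \cite{HJK}]\label{HJK}
If $\Delta$ is sufficiently large, then
$\chi\le\ceil{0.881(\Delta+1)+0.119\,\omega}$.
\end{thm}

Let $d(v)$ be the degree of a vertex $v$, and let $\omega(v)$ be the size of a
largest clique containing $v$. King~\cite{KingThesis} conjectured the local
bound $\chi\le\max_v\ceil{\frac12(d(v)+1)+\frac12\omega(v)}$. Kelly and
Postle~\cite{KP} proved a local bound with a small $\varepsilon$, under some
further assumptions.

All of these $\varepsilon$-results are probabilistic. When $\omega$ is very
small, there are older bounds that hold for every $\Delta$. Borodin and
Kostochka~\cite{BK}, Catlin~\cite{Catlin}, and Lawrence~\cite{Lawrence} proved
that $K_4$-free graphs satisfy $\chi\le\frac34(\Delta+2)$. For triangle-free
graphs, Kostochka reached the coefficient $\frac23$.

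\begin{thm}[Kostochka; see \cite{RabernDestroy}]\label{KostTriangle}
If $\omega\le2$, then $\chi\le2\ceil{\frac{\Delta+2}{3}}$.
\end{thm}

\subsection{Our contribution}
Our main result is Conjecture~\ref{ReedThird} with the right side rounded up.
We prove it in local form.

\begin{thm}\label{Main}
Every graph $G$ satisfies
\[
\chi(G)\le\max_{v\in V(G)}\ceil{\tfrac23(d(v)+1)+\tfrac13\omega(v)}.
\]
In particular, $\chi\le\ceil{\frac23(\Delta+1)+\frac13\omega}$.
\end{thm}

This raises the constant in Theorem~\ref{HJK} from $0.119$ to $\frac13$ and
removes the restriction on $\Delta$. In terms of cliques, it says that
$\chi>\Delta-s$ forces $\omega\ge\Delta-3s-1$, for every integer $s$.

We derive Theorem~\ref{Main} from the slightly sharper Theorem~\ref{EvenMain}.
That theorem also extends Theorem~\ref{KostTriangle} to $K_4$-free graphs, and
it gives Conjecture~\ref{ReedThird} exactly for three of the six residues of
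$2\Delta+\omega$ modulo $6$ (see Corollary~\ref{Consequences}). A closer look
at the case $\chi=\Delta$ gives the following improvement of
Theorem~\ref{CRBig}.

\begin{thm}\label{DeltaMinusTwo}
If $\chi\ge\Delta\ge9$ and $\Delta\ne10$, then $\omega\ge\Delta-2$. In
particular, every graph with $\chi=\Delta=9$ contains $K_7$.
\end{thm}

We do not settle any of Conjectures~\ref{BKConj}, \ref{ReedHalf} and
\ref{ReedThird} in full. For the last of these we miss by at most one color.

The proofs build on two known ideas. The first is to split the colors into
groups and minimize the number of edges inside the groups. This goes back to
Lov\'asz~\cite{Lovasz}, and we use it in the form due to Mozhan~\cite{Mozhan},
which was developed in~\cite{RabernHigh,BigCliques}. Like the proof of
Theorem~\ref{KostTriangle}, ours uses groups of two colors. The second idea is
that the vertices having the same unique neighbor in a maximum independent set
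form a clique. This underlies Fajtlowicz's bound on the independence
number~\cite{Fajtlowicz} and the fractional version of
Conjecture~\ref{ReedHalf}~\cite{MR}.

What is new is the way the two are combined. We distinguish one color in each
pair, and we maximize the number of vertices with distinguished colors
\emph{before} minimizing the number of uncolored vertices. It follows that
vertices competing for the same place in the coloring are adjacent, however
much recoloring separates them. We then count competitors and places, much as
in the proof of Hall's Theorem by alternating trees.

\section{Sites and the Main Result}\label{SitesSection}
This section contains the proofs of Theorems~\ref{Main}
and~\ref{DeltaMinusTwo}. They use three short recoloring lemmas, which we
postpone to Section~\ref{RecolorSection}. Those lemmas depend only on the next
two definitions.

Fix a graph $G$ and a positive integer $t$. We use the colors $1,\ldots,2t$.
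For $1\le j\le t$, the colors $2j-1$ and $2j$ make up \emph{pair $j$}. Odd
colors are \emph{heavy} and even colors are \emph{light}. We identify an
induced subgraph with its vertex set.

\begin{defn}\label{OptimalDef}
A \emph{state} is a proper coloring of some of the vertices of $G$. Its
uncolored vertices are \emph{holes}. For a state $\sigma$, let $V_j(\sigma)$ be
the subgraph induced by the vertices with a color in pair $j$. A state is
\emph{optimal} if
\begin{itemize}
\item[(O1)] it has as many vertices with heavy colors as possible;
\item[(O2)] subject to (O1), it has as few holes as possible; and
\item[(O3)] subject to (O1) and (O2), it minimizes
$\sum_{j}|E(V_j(\sigma))|$.
\end{itemize}
\end{defn}

\begin{defn}\label{OpenDef}
Pair $j$ is \emph{open} for a hole $x$ of $\sigma$ if $x$ has exactly two
neighbors in $V_j(\sigma)$. An \emph{even path} is a path with an even number
of vertices.
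\end{defn}

Let $x$ be a hole of an optimal state $\sigma$. By Lemma~\ref{SeesAll}, at
least $3t-d(x)$ pairs are open for $x$. If pair $j$ is one of them, then by
Lemma~\ref{Slide} the component of $V_j(\sigma)+x$ containing $x$ is an odd
cycle $C$. The same lemma says that, for any $y\in C$, we get another optimal
state by uncoloring $y$ and coloring $C-y$ with pair $j$. We call this
\emph{sliding the hole to $y$}.

\subsection{Growing a tree of sites}\label{TreeSection}
Suppose that $G$ is not $2t$-colorable. Fix an optimal state $\sigma_0$ and a
hole $r$ of $\sigma_0$. Any other holes of $\sigma_0$ stay uncolored
throughout. A \emph{site in pair $j$} is a component of $V_j(\sigma_0)$.

A slide from $x$ to $y$ around $C$ replaces the component $C-x$ by the
component $C-y$. It changes no other component in any pair. So we can follow
each site through a sequence of slides starting at $\sigma_0$. We call the
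component that it has become its \emph{content} in the resulting state.

We now choose a set of vertices, called \emph{tokens}, and for each token $x$
an optimal state $\sigma_x$ in which $x$ is a hole. The first token is $r$,
with $\sigma_r=\sigma_0$. Tokens wait in a first-in, first-out queue, and each
is processed once, as follows.

Let $x$ be the token being processed. For each pair that is open for $x$ in
$\sigma_x$, the two neighbors of $x$ in that pair are the ends of the content
of some site $S$. We call $S$ an \emph{option} of $x$. If $S$ is not an option
of any earlier token, then we say that $S$ is now \emph{reached}, and that $x$
is its \emph{parent}. In this case none of the slides leading from $\sigma_0$
to $\sigma_x$ took place at $S$. So the content of $S$ is $S$ itself, and
$C_S:=S+x$ is an induced odd cycle. Each $y\in S$ becomes a token with
\emph{home} $S$ and joins the queue. We form $\sigma_y$ from $\sigma_x$ by
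sliding the hole to $y$.

Sites are disjoint and do not contain $r$, so no vertex becomes a token twice
and the process ends. A token $y$ is \emph{below} a token $c$ if the parent of
the home of $y$ is either $c$ or a token below $c$. A reached site is below $c$
if its vertices are. The following properties are immediate by induction.

\begin{itemize}
\item[(T1)] The number of tokens is $1+\sum_S|S|$, summed over the reached
sites.
\item[(T2)] In each $\sigma_x$, an unreached site is its own content, and a
reached site $S$ has content $C_S-c$ for some $c\in C_S$. If $x$ equals or is
below a vertex of $S$, then $c$ is that vertex. Otherwise $c$ is the parent of
$S$.
\item[(T3)] A reached site $S$ is an option of each $x\in C_S$. The states
$\sigma_x$ with $x\in C_S$ differ only on $C_S$, where they use only the pair
of $S$.
\item[(T4)] In $\sigma_x$, each token other than $x$ lies in the content of a
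reached site, and this content is an even path.
\end{itemize}

\begin{defn}
For a reached site $S$, let $Q(S)$ be the set of tokens that have $S$ as an
option. The \emph{position} of $x\in Q(S)$ is the vertex $c$ such that the
content of $S$ in $\sigma_x$ is $C_S-c$. Let $Q_c(S)$ be the set of tokens in
$Q(S)$ with position $c$.
\end{defn}

Note that $c\in Q_c(S)$ for each $c\in C_S$. If $S$ is in pair $j$ and
$x\in Q_c(S)$, then the neighbors of $x$ in $V_j(\sigma_x)$ are exactly the two
neighbors of $c$ on $C_S$.

The next lemma is the source of all our cliques.

\begin{lem}\label{Cliques}
If $S$ is a reached site and $cc'$ is an edge of $C_S$, then
$Q_c(S)\cup Q_{c'}(S)$ is a clique. In particular, if $|S|=2$, then $Q(S)$ is a
clique.
\end{lem}
\begin{proof}
Suppose not. By symmetry, there are distinct nonadjacent tokens $x\in Q_c(S)$
and $x'\in Q_c(S)\cup Q_{c'}(S)$. Let $c''$ be the neighbor of $c$ on $C_S$
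other than $c'$, and let $j$ be the pair of $S$.

The only option of $x$ in pair $j$ is $S$, and in $\sigma_x$ the vertex $x$ has
no neighbor in the content of any other site in pair $j$. So (T2) and (T3) give
the following.
\begin{itemize}
\item[(a)] The vertex $x$ has no neighbor in an unreached site in pair $j$.
\item[(b)] If $T\ne S$ is a reached site in pair $j$, then $x\notin C_T$, and
$x$ has at most one neighbor in $C_T$.
\item[(c)] All neighbors of $x$ in $C_S$ are among $c''$, $c$ and $c'$.
\end{itemize}

Now consider $\sigma_{x'}$. We claim that $x\notin V_j(\sigma_{x'})$.
Otherwise, by (b) and (T4), $x$ lies in the content of $S$. Then $x\in C_S$, so
$x=c$, and $x'$ must have position $c'$. But every token with position $c'$ is
adjacent to $c$, a contradiction. Hence, by (T4), in $\sigma_{x'}$ the vertex
$x$ lies in some other pair, in a component that is an even path.

Form $\tau$ from $\sigma_{x'}$ by sliding the hole to $c''$. The content of $S$
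in $\tau$ is obtained from $C_S+x'$ by deleting $c''$ and one of $c$ and $c'$.
Since $x$ is not adjacent to $x'$, (c) shows that $x$ has at most one neighbor
in this content. Together with (a) and (b), this shows that each component of
$V_j(\tau)$ containing a neighbor of $x$ is an even path and contains only one
such neighbor. This contradicts Lemma~\ref{Gain}.
\end{proof}

\subsection{Counting tokens}
Call a reached site $S$ \emph{short} if $|S|=2$, and \emph{long} otherwise. We
will have each token share a unit of charge among its options, and then show
that on average a site $S$ receives at most $|S|$. This contradicts (T1).

For short sites, Lemma~\ref{Cliques} is all we need. A long site can receive
too much, since $Q(S)$ may look like an odd cycle with every vertex blown up to
a large clique. Here we use the tree. If no long site is below a vertex
$c\in S$, then some of the charge from $Q_c(S)$ can be passed on to short
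sites. On average, a long site has at most one vertex where this fails. The
following inequality does the accounting.

\begin{lem}\label{CycleInequality}
Let $L\ge5$ be odd, and let $z_0,\ldots,z_{L-1}$ be nonnegative reals with
$z_i+z_{i+1}\le2$ for all $i$, with indices taken modulo $L$. If $F$ is a set
of $f+1$ indices, where $f\ge0$, then
\[
\sum_{i\in F}z_i+\frac23\sum_{i\notin F}z_i\le L-1+\frac{f-1}{3}.
\]
\end{lem}
\begin{proof}
Write $\Phi(z)$ for the left side and $M$ for the right side. Let
$\mu=\min_i z_i$, so $0\le\mu\le1$, and put $z'_i=z_i-\mu$. Since $L\ge5$, we
have $\Phi(1,\ldots,1)=\frac{2L+1+f}{3}\le M$. So it suffices to show that
$\Phi(z')\le(1-\mu)M$.

We have $z'_i+z'_{i+1}\le2(1-\mu)$ for all $i$, and some $z'_i$ is zero.
Splitting the other indices into consecutive pairs gives
$\sum_i z'_i\le(1-\mu)(L-1)$. This is enough when $f\ge1$. When $f=0$,
\[
\Phi(z')\le\frac23\sum_i z'_i+\frac13\max_i z'_i\le(1-\mu)\frac{2L}{3}
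\le(1-\mu)\left(L-\frac43\right).\qedhere
\]
\end{proof}

\begin{thm}\label{EvenMain}
Let $t$ be a positive integer. If $2d(v)+\omega(v)<6t$ for every vertex $v$ of
$G$, then $G$ is $2t$-colorable.
\end{thm}
\begin{proof}
Suppose not, and grow the tree of Section~\ref{TreeSection}. By
Lemma~\ref{SeesAll}, each token $x$ has at least
$3t-d(x)\ge\frac{\omega(x)+1}{2}$ options. Let $u(x)$ be the reciprocal of its
number of options. Then
\begin{equation}\label{Share}
u(x)\le\frac{2}{n+1}\quad\text{whenever $x$ lies in a clique of size $n$.}
\end{equation}
A vertex $c$ of a long site is \emph{terminal} if no long site is below $c$.
Give each token charge $1$, and apply the following two rules.
\begin{itemize}
\item[(R1)] Each token $x$ gives $u(x)$ to each of its options.
\item[(R2)] If $c$ is a terminal vertex of a long site $S$ and
$y\in Q_c(S)-c$, then $S$ gives $u(y)/2$ to the home of $y$.
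\end{itemize}
In (R2), the token $y$ is below $c$, by (T2). So the home of $y$ is short, and
$S$ is the first long site that we meet when we go up the tree from $y$. Hence
(R2) applies to each token $y$ at most once.

First let $S$ be short, and put $n=|Q(S)|$. By Lemma~\ref{Cliques}, $Q(S)$ is a
clique, and it contains both tokens with home $S$. By \eqref{Share}, the final
charge of $S$ is at most
\[
n\cdot\frac{2}{n+1}+2\cdot\frac{1}{n+1}=2=|S|.
\]

Now let $S$ be long. For $c\in C_S$, put $a_c=|Q_c(S)|$, let $u_c$ be the
largest value of $u$ on $Q_c(S)$, and put $z_c=(a_c+\frac12)u_c$. If $cc'$ is
an edge of $C_S$, then Lemma~\ref{Cliques} and \eqref{Share} show that $u_c$
and $u_{c'}$ are at most $2/(a_c+a_{c'}+1)$. Thus $z_c+z_{c'}\le2$.

The charge that $S$ keeps from the tokens in $Q_c(S)$ is at most
$a_cu_c\le z_c$. If $c$ is a terminal vertex of $S$, then it is at most
\[
u_c+(a_c-1)\frac{u_c}{2}\le\frac23z_c,
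\]
since $a_c\ge1$. Let $f(S)$ be the number of vertices of $S$ that are not
terminal. We apply Lemma~\ref{CycleInequality} to $C_S$, taking $F$ to consist
of these vertices and the parent of $S$. It shows that the final charge of $S$
is at most $|S|+\frac{f(S)-1}{3}$.

For each nonterminal vertex $c$ of a long site, choose a long site $T$ below
$c$ that is as close to $c$ in the tree as possible. When we go up the tree
starting at the parent of $T$, the first token we meet that has a long home is
$c$. So $T$ determines $c$. Hence $\sum_Sf(S)$, summed over the long sites, is
at most the number of long sites.

It follows that the total charge is at most $\sum_S|S|$, summed over all
reached sites. But the total charge is the number of tokens, which contradicts
(T1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $k$ be the maximum in the statement, so $2d(v)+\omega(v)\le3k-2$ for every
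$v$. If $k=1$, then $G$ has no edges. If $k$ is even, apply
Theorem~\ref{EvenMain} with $t=k/2$. If $k\ge3$ is odd, use one color on a
maximal independent set $I$. Every other vertex has a neighbor in $I$, so in
$G-I$ we have $2d(v)+\omega(v)\le3k-4<3(k-1)$. By Theorem~\ref{EvenMain}, $G-I$
is $(k-1)$-colorable.
\end{proof}

\begin{cor}\label{Consequences}
Every $K_4$-free graph satisfies $\chi\le2\ceil{\frac{\Delta+2}{3}}$. Also,
Conjecture~\ref{ReedThird} holds whenever $2\Delta+\omega$ is congruent to $1$,
$4$ or $5$ modulo $6$.
\end{cor}
\begin{proof}
For the first statement, apply Theorem~\ref{EvenMain} with
$t=\ceil{(\Delta+2)/3}$. If $2\Delta+\omega\equiv1\pmod3$, then
$\frac23(\Delta+1)+\frac13\omega$ is an integer, and we use Theorem~\ref{Main}.
If $2\Delta+\omega=6t-1$, then Theorem~\ref{EvenMain} gives
$\chi\le2t<\frac23(\Delta+1)+\frac13\omega$.
\end{proof}

\subsection{Graphs with \texorpdfstring{$\chi=\Delta$}{chi = Delta}}
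Our goal in this subsection is Lemma~\ref{OddDelta}, which treats
$\Delta=2t+1$ and $\omega=2t-2$. Here $2\Delta+\omega=6t$, so short sites have
no room for the charge sent by (R2). In exchange, we can show that long sites
have few tokens.

Assume that $t\ge4$, that $\Delta(G)\le2t+1$, and that $G$ is not
$2t$-colorable. Grow the tree of Section~\ref{TreeSection}. By
Lemma~\ref{SeesAll}, a hole of an optimal state has at most one pair that is
not open, and it has exactly three neighbors in such a pair.

Fix a long site $S$, say in pair $1$. Write $C_S=c_0c_1\cdots c_{L-1}$, where
$c_0$ is the parent of $S$ and indices are taken modulo $L$. Put
$Q_i=Q_{c_i}(S)$. For $i\ne0$, put $B_i=Q_i-c_i$. Each $y\in B_i$ is below
$c_i$, so by (T2) its home is its own content in each of the states
$\sigma_{c_0},\ldots,\sigma_{c_{L-1}}$. By the \emph{pair of $y$} we mean the
pair of its home.

\begin{lem}\label{Twins}
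Let $x,w\in Q_i$ be distinct, let $h\in\{i-1,i+1\}$, and form $\tau$ from
$\sigma_x$ by sliding the hole to $c_h$. Then $w\notin V_1(\tau)$. Further,
suppose that $w$ is a hole of an optimal state $\tau'$ with
$V_1(\tau')=V_1(\tau)$. Then pair $1$ is not open for $w$ in $\tau'$, and
$V_1(\sigma_w)\ne V_1(\sigma_x)$.
\end{lem}
\begin{proof}
Note that $V_1(\tau)=V_1(\sigma_x)+x-c_h$. By Lemma~\ref{Cliques}, $w$ is
adjacent to $x$. The only neighbors of $x$ in $V_1(\sigma_x)$ are $c_{i-1}$ and
$c_{i+1}$, and these are not in $Q_i$. So $w\notin V_1(\tau)$.

Let $c$ be the one of $c_{i-1},c_{i+1}$ other than $c_h$. The content of $S$ in
$\tau$ is a path on $L-1\ge4$ vertices. It contains the edge $xc$, so $x$ and
$c$ are not its two ends. Since $w$ is adjacent to both, Lemma~\ref{Slide}
shows that pair $1$ is not open for $w$ in $\tau'$. If
$V_1(\sigma_w)=V_1(\sigma_x)$, then the neighbors of $w$ in $V_1(\tau)$ are
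exactly $x$ and $c$. Then pair $1$ is open after all, a contradiction.
\end{proof}

\begin{lem}\label{OtherPositions}
Let $i\ne0$ and $h\in\{i-1,i+1\}$. If $y\in B_i$, then the pair of $y$ is not
open for $c_h$ in $\sigma_{c_h}$.
\end{lem}
\begin{proof}
Suppose it is open, and let $D$ be the home of $y$. We use Lemma~\ref{Twins}
with $x=c_i$ and $w=y$, so that $V_1(\tau)=V_1(\sigma_{c_h})$. Its first
statement shows that $D$ is not in pair $1$.

Since $y$ is adjacent to $c_h$, the site $D$ is an option of $c_h$. So $D$ has
been reached by the time that we finish processing $c_h$. Every token below
$c_i$ joins the queue after $c_h$. Since $D$ is below $c_i$, its parent must be
$c_i$ itself. Now $V_1(\sigma_y)=V_1(\sigma_{c_i})$, by (T3). But from
$\sigma_{c_h}$ we can slide the hole to $y$ without changing pair $1$. This
contradicts Lemma~\ref{Twins}.
\end{proof}

\begin{lem}\label{ParentPosition}
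We have $|Q_0|\le t$. If $|Q_0|=t$, then $B_1$ and $B_{L-1}$ are empty.
\end{lem}
\begin{proof}
Since $t\ge4$, we may assume that $|Q_0|\ge4$. By (T4) and Lemma~\ref{Twins},
in $\sigma_{c_0}$ the vertices of $Q_0-c_0$ have colors in pairs $2,\ldots,t$.
We show that no two of them are in the same pair, which gives $|Q_0|\le t$.

Suppose that $x$ and $w$ are in the same pair. They are adjacent, so they lie
in the content of the same reached site, which is not in pair $1$. By (T3),
$V_1(\sigma_x)=V_1(\sigma_w)$. Form $\tau$ from $\sigma_x$ by sliding the hole
to $c_1$. By Lemma~\ref{Twins}, no further slides in pairs $2,\ldots,t$ can
make $w$ a hole.

The set $Q_0-x$ is a clique of at least three neighbors of $c_1$. In $\tau$
these vertices lie in pairs $2,\ldots,t$, in components that are paths. So they
are not all in one pair, and some $v\in Q_0-x$ is in a pair that is open for
$c_1$. Slide the hole to $v$. By the previous paragraph, $v\ne w$. By
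Lemma~\ref{Twins}, pair $1$ is not open for $v$, so every other pair is. As $w$
is a neighbor of $v$ in one of those pairs, we can slide the hole to $w$. This
is a contradiction.

Finally, suppose that $|Q_0|=t$ and $y\in B_1\cup B_{L-1}$. By
Lemma~\ref{OtherPositions}, the pair of $y$ is not pair $1$. So in
$\sigma_{c_0}$ some $w\in Q_0-c_0$ is in the same pair as $y$. By
Lemma~\ref{Cliques}, $w$ is adjacent to $y$, and thus lies in the home of $y$.
Now $w$ is below $c_1$ or $c_{L-1}$. By (T2), its position is not $c_0$, a
contradiction.
\end{proof}

\begin{lem}\label{OddDelta}
Let $t\ge4$. If $\Delta(G)\le2t+1$ and $\omega(G)\le2t-2$, then $G$ is
$2t$-colorable.
\end{lem}
\begin{proof}
Suppose not, and grow the tree. Each token has at least $t-1$ options, so by
(T1) some reached site $S$ has $|Q(S)|>(t-1)|S|$. If $S$ is short, then $Q(S)$
is a clique on more than $2t-2$ vertices. So $S$ is long, and we use the
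notation above. Put $a=|Q_0|$, $b_i=|B_i|$ and $b=b_1+\cdots+b_{L-1}$. Since
$|Q(S)|=a+b+L-1$, we have
\begin{equation}\label{TooMany}
a+b>(t-2)(L-1).
\end{equation}

List the sets $B_i$ in the order
\[
B_2,B_4,\ldots,B_{L-1},B_1,B_3,\ldots,B_{L-2}.
\]
Two consecutive sets in this list are $B_{h-1}$ and $B_{h+1}$ for some $h$. By
Lemma~\ref{OtherPositions}, their vertices are neighbors of $c_h$ in the one
pair that is not open for $c_h$. So they are all in the same pair, and there
are at most three of them. Thus $b\le\frac32(L-1)$. Since homes are paths, a
clique of tokens in one pair has at most two vertices. In particular,
$b_i\le2$ for each $i$.

If $t\ge5$, then Lemma~\ref{ParentPosition} gives
$a\le t\le4(t-\frac72)\le(t-\frac72)(L-1)$. Together with the bound on $b$,
this contradicts \eqref{TooMany}. So $t=4$, and \eqref{TooMany} says that
$a+b>2(L-1)$.

If $a=4$, then $b_1=b_{L-1}=0$ by Lemma~\ref{ParentPosition}. Then
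$a+b\le4+2(L-3)=2(L-1)$, a contradiction. So $a\le3$, and
$3+\frac32(L-1)\ge a+b>2(L-1)$. This forces $L=5$ and $b=6$. Hence
$b_2+b_4=b_1+b_3=3$, and none of the four sets is empty. It follows that all of
their vertices are in one pair. But $B_1\cup B_2$ and $B_3\cup B_4$ are
cliques, by Lemma~\ref{Cliques}. So $b\le4$, a contradiction.
\end{proof}

For even $\Delta$ we use a theorem of King~\cite{KingHitting}: a graph with
$\omega>\frac23(\Delta+1)$ has an independent set that meets every maximum
clique.

\begin{proof}[Proof of Theorem~\ref{DeltaMinusTwo}]
Suppose that $\omega\le\Delta-3$. We show that $\chi\le\Delta-1$. For odd
$\Delta\ge9$, this is Lemma~\ref{OddDelta}. So let $\Delta\ge12$ be even. If
$\omega=\Delta-3$, then $\omega>\frac23(\Delta+1)$, and we let $I$ be a maximal
independent set meeting every maximum clique. Otherwise let $I$ be any maximal
independent set. In both cases $G-I$ has maximum degree at most $\Delta-1$ and
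clique number at most $\Delta-4$. By Lemma~\ref{OddDelta}, it is
$(\Delta-2)$-colorable. We use one more color on $I$.
\end{proof}

Combining Theorems~\ref{CREquiv} and~\ref{DeltaMinusTwo} narrows what remains
of the Borodin--Kostochka conjecture.

\begin{cor}
Conjecture~\ref{BKConj} is true if and only if every graph with $\chi=\Delta=9$
that contains $K_7$ also contains $K_3\vee E_6$.
\end{cor}

Our argument stops at $K_7$ because it only slides in open pairs. When
$\Delta=9$, a hole in a $K_7$ may have all three of its options inside that
clique. For a similar reason, it does not decide whether triangle-free graphs
with $\Delta=5$ are $4$-colorable, as both Conjectures~\ref{ReedHalf}
and~\ref{ReedThird} predict. There a hole may have only one open pair.

\section{Recoloring lemmas}\label{RecolorSection}
We now prove the three lemmas used above. Here $G$ is any graph and $t$ is any
positive integer. We use only Definitions~\ref{OptimalDef} and~\ref{OpenDef}.

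\subsection{Sliding a hole}

\begin{lem}\label{SeesAll}
If a state satisfies (O1) and (O2), then each hole $x$ has a neighbor of every
color. Consequently, at least $3t-d(x)$ pairs are open for $x$.
\end{lem}
\begin{proof}
If no neighbor of $x$ has some color, then give that color to $x$. This
contradicts (O1) if the color is heavy, and (O2) if it is light. So $x$ has at
least two neighbors in each pair. If exactly $p$ pairs are open, then
$d(x)\ge2p+3(t-p)=3t-p$.
\end{proof}

The next lemma is Mozhan's lemma~\cite{Mozhan} (see also~\cite{RabernHigh}) for
groups of two colors. We include a proof, because our states must also respect
(O1).

\begin{lem}\label{Slide}
Let $x$ be a hole of an optimal state $\sigma$, and let pair $j$ be open for
$x$. Then the component $C$ of $V_j(\sigma)+x$ containing $x$ is an odd cycle.
For each $y\in C$, uncoloring $y$ and properly coloring $C-y$ with pair $j$
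gives an optimal state.
\end{lem}
\begin{proof}
By Lemma~\ref{SeesAll}, the two neighbors of $x$ in $C$ have different colors.
Let $v$ be either of them. Form $\sigma'$ by giving $x$ the color of $v$ and
uncoloring $v$. This is a state, and it uses each color as often as $\sigma$
does. So it satisfies (O1) and (O2). Also,
$V_j(\sigma')+v=V_j(\sigma)+x$.

Let $d_C(v)$ be the degree of $v$ in $C$. Lemma~\ref{SeesAll}, applied to
$\sigma'$, gives $d_C(v)\ge2$. The sum in (O3) has changed by $2-d_C(v)$, so
$d_C(v)\le2$. Hence $\sigma'$ is optimal, and pair $j$ is open for $v$ in
$\sigma'$.

Repeating this step along paths of $C$ starting at $x$ shows that every vertex
of $C$ has degree two in $C$. So $C$ is a cycle. The path $C-x$ is properly
$2$-colored with different colors on its ends, so $C$ is odd. For any $y\in C$,
the even path $C-y$ has as many edges as $C-x$, and its proper $2$-colorings
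use each color equally often. Thus the state described in the lemma is optimal.
\end{proof}

\subsection{Gaining a heavy vertex}

\begin{lem}\label{Gain}
Let $\sigma$ be an optimal state, and let $i\ne j$. Suppose that $x$ lies in a
component of $V_i(\sigma)$ that is an even path. Then some component of
$V_j(\sigma)$ either contains two neighbors of $x$, or contains a neighbor of
$x$ and is not an even path.
\end{lem}
\begin{proof}
Suppose not. Exchanging the two colors of a pair on one component keeps the
coloring proper. If the component is an even path, this does not change the
number of vertices with heavy colors. By such exchanges, we can make $x$ light
and make every neighbor of $x$ in $V_j(\sigma)$ light. Now recolor $x$ with the
heavy color of pair $j$. This contradicts (O1).
\end{proof}

Finally, we explain why the coloring in Theorem~\ref{Main} can be found in
polynomial time, even though finding an optimal state is hard. It suffices to
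find the coloring in Theorem~\ref{EvenMain}. Compare states lexicographically
by the three quantities in (O1)--(O3). If $G$ has $n$ vertices, then these
triples take $O(n^4)$ values.

Given any state with a hole, start growing the tree of
Section~\ref{TreeSection} from it, and test the conclusions of
Lemmas~\ref{SeesAll}, \ref{Slide} and~\ref{Cliques}. This takes polynomial
time, since there are at most $n$ tokens. The count in the proof of
Theorem~\ref{EvenMain} shows that one of these conclusions fails. The proof of
that lemma then constructs a strictly better state. So, starting from the state
with no colored vertices, we reach a state with no holes after $O(n^4)$ rounds.

\end{document}
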